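\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks
\begin{document}
\title[Blow-up for the viscous shallow water equations]{Finite-time blow-up for the 2D viscous shallow water equations with no-slip boundary condition}
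\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D viscous shallow water equations, without external force, in a smooth bounded domain with the no-slip boundary condition. Classical solutions are known to be global for small smooth data and, in a disc, for large axisymmetric data. We prove that they are not global in general. For every such domain and every $m$, we construct $C^m$ data with strictly positive height whose solution dries up at a single boundary point in finite time. The velocity stays bounded and its gradient blows up. The data can be arbitrarily close to the rest state in the critical space $H^1\times L^2$, and the lifespan can be arbitrarily short.
\end{abstract}
\maketitle

\section{Introduction}
In a bounded domain $\Omega\subset\RR^2$ with a no-slip wall, the viscous shallow water equations are
\begin{equation}\label{sw}
\left\{\begin{aligned}
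&\partial_th+\Div(hu)=0,&&t>0,\ \xx\in\Omega,\\
&h(\partial_tu+u\cdot\nabla u)-\nu\Div(h\nabla u)+h\nabla h=0,\qquad&&t>0,\ \xx\in\Omega,\\
&u|_{\partial\Omega}=0,\qquad (h,u)|_{t=0}=(h_0,u_0).
\end{aligned}\right.
\end{equation}
Here $h>0$ is the height of the water, $u$ is its horizontal velocity and $\nu>0$ is the viscosity.

Bui \cite{Bui} proved that \eqref{sw} has a unique local classical solution. Kloeden \cite{Kl} and Sundbye \cite{Su96} showed that it is global for small smooth data, and the corresponding results in $\RR^2$ are in \cite{Su98,WX}. The Cauchy problem is locally well-posed in the critical spaces $\dot B^{2/p}_{p,1}\times\dot B^{2/p-1}_{p,1}$ for $p<4$, see \cite{CMZ08,CMZ10,Dan}. Norm inflation was found by Li, Hong and Zhu \cite{LHZ} for $p>4$, and by Chen and Nie \cite{CN} at the endpoint $p=4$. These ill-posedness results show that a critical norm can grow quickly. They do not decide whether a regular solution ever breaks down.

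For large data, the entropy of Bresch and Desjardins \cite{BD} leads to global weak solutions, see Vasseur and Yu \cite{VY}. Whether regular solutions are global is a long-standing problem; see Lions \cite{Li} and the discussion in \cite{CZZ}. They are global in one dimension \cite{Ha}. The same was recently proved for radial data by Huang, Meng and Zhang \cite{HMZ} and by Chen, Zhang and Zhu \cite{CZZ}. Huang, Lei and Meng \cite{HLM} then proved global regularity for \eqref{sw} in a disc for arbitrary axisymmetric data with swirl. Singularities arising from positive density are known for other viscosity laws in three dimensions. There are implosions when the viscosity is constant \cite{MRRS} or a small power of the density \cite{CLZ}, and Huang and Li \cite{HL} found radial flows that form a vacuum at the boundary when the viscosity is superlinear. To our knowledge, no breakdown from positive height was known for \eqref{sw}.

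We take $\nu=1$ and write the momentum equation as
\begin{equation}\label{sw1}
\partial_tu+u\cdot\nabla u-\Delta u-\nabla\ln h\cdot\nabla u+\nabla h=0.
\end{equation}
In this paper we show that global regularity fails for \eqref{sw} in every smooth bounded domain.

\begin{theorem}\label{thm}
Let $\Omega\subset\RR^2$ be a smooth bounded domain, $\xx_*\in\partial\Omega$, $m\ge3$ and $\delta>0$. There exist $T\in(0,\delta)$ and $(h_0,u_0)\in C^m(\overline\Omega)$ with
\[
\min_{\overline\Omega}h_0>0,\qquad \|h_0-1\|_{H^1}+\|u_0\|_{L^2}<\delta,
\]
such that \eqref{sw} has a bounded solution $(h,u)$ which is of class $C^m$, with $h>0$, on $([0,T]\times\overline\Omega)\setminus\{(T,\xx_*)\}$, and which blows up at $(T,\xx_*)$. More precisely, for some $\e>0$ and all $t$ close to $T$,
\begin{equation}\label{rates}
-\ln h(t,\xx_*)\sim(T-t)^{-\e},\qquad|\nabla u(t,\xx_*)|\sim(T-t)^{-1-\e}.
\end{equation}
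\end{theorem}

Here and below, $\sim$ means that the ratio of the two sides lies between two positive constants.

\begin{remark}
Classical solutions are unique, so these data admit no global classical solution with positive height. In particular, the symmetry assumption in \cite{HLM} cannot be removed for \eqref{sw}. The space $H^1\times L^2$ is the level of the energy and of the Bresch--Desjardins entropy. In the plane it embeds in $\dot B^{1/2}_{4,2}\times\dot B^{-1/2}_{4,2}$. There is no conflict with the small data theory, because $h_0$ is close to zero near $\xx_*$.
\end{remark}

\begin{remark}
The data depend on $m$, and we do not claim that they are $C^\infty$ or that the blow-up is stable. The proof uses the wall and the form $h\nabla u$ of the stress. It does not cover the Cauchy problem in $\RR^2$ or the symmetric stress.
\end{remark}

\begin{remark}
We describe the mechanism. Suppose that the water leaves the wall $\{y=0\}$ in an oblique direction $(b,1)$. If inertia and pressure are dropped, the height $e^{W(y-t)}$ and the speed $1-e^{-Wy}$ give an exact solution, which dries the wall at the rate $W$. In one dimension the Bresch--Desjardins identity prevents $W$ from growing. A slope of $\ln h$ along the wall does change $W$, see \eqref{wall}. Writing $\tau=T-t$ and $\ln h\approx\Phi(\tau+y,x)$, we are led to
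\begin{equation}\label{red}
b\,\partial_x\Phi=\partial_\tau\ln\partial_\tau\Phi .
\end{equation}
Thus $W=\partial_\tau\Phi$ solves the logarithmic diffusion equation, with $x$ in the role of time. In the Appendix we construct a solution with an isolated singularity.

As an evolution in $t$, equation \eqref{red} is ill-posed, with the same square-root growth rate as the Prandtl equation \cite{GD}. We therefore cannot correct the ansatz by solving a Cauchy problem. We show that, for small $b$, all of the linearized flow near the wall is damped except for two functions on the wall. These two are found from a boundary value problem in time, in the spirit of the Lyapunov--Perron method, so the initial data are an output of the construction. As in \cite{AM,Dan}, the correction is a Lagrangian displacement. It has to be smoother on the wall than in the interior, and we measure it in a simple version of Bony's two-microlocal spaces \cite{Bo}.
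\end{remark}

\section{Preliminaries}
Fix an integer $I\ge\max\{m+4,10\}$ and put $s=I+4$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. In this section $(x,\eta)\in\RR^2_+=\RR\times(0,\infty)$, and
\[
Y=1-e^{-\eta},\qquad Y'=e^{-\eta},\qquad \tr_jF=\partial_\eta^jF|_{\eta=0}.
\]
For integers $0\le\sigma\le3$ and $n\ge\sigma$ we use the sum spaces
\[
\HH^n_\sigma=\sum_{j=0}^{\sigma}Y^jH^{n-j}(\RR^2_+),\qquad\HH^n=\HH^n_3,\qquad \HH^n_\pm=e^{\pm\eta/2}\HH^n,\qquad H^n_\pm=e^{\pm\eta/2}H^n .
\]
Clearly $\HH^n_\sigma\subset\HH^{n'}_{\sigma'}$ if $n\ge n'$ and $n-\sigma\ge n'-\sigma'$, and $\nabla$ maps $\HH^{n+1}_\sigma$ to $\HH^n_\sigma$. These spaces are preserved by smooth multipliers and by smooth changes of variables that preserve the boundary, with bounds polynomial in finitely many derivatives.

Put $n_0=\sigma_0=0$, and $n_l=\min\{2l,l+4\}$, $\sigma_l=n_l-l-1$ for $l\ge1$. On a unit time interval we define, for $a=0,2$,
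\begin{equation}\label{Fa}
\|F\|_{\mathcal F^a}=\sum_{l=0}^I\|\partial_t^{I-l}F\|_{L^2_t\HH^{n_l+a}_{\sigma_l}} .
\end{equation}
The term $l=I$ is the norm of $L^2_t\HH^{s+a}$. The indices are chosen so that
\begin{equation}\label{ladder}
\HH^{n_l+2}_{\sigma_l}\subset\HH^{n_{l+1}}_{\sigma_{l+1}},\qquad
\nabla\HH^{n_{l+1}+a}_{\sigma_{l+1}}\subset\HH^{n_l+a}_{\sigma_l},\qquad
\HH^{l+4+a}\subset\HH^{n_l+a}_{\sigma_l}.
\end{equation}

\begin{lemma}\label{spaces}
{\rm(i)} For $j\le2$, $\tr_j$ maps $\HH^n$ to $H^{n-j-1/2}(\RR)$. If $i\le 3$ and the first $i$ traces of $F\in\HH^n$ vanish, then $F\in\sum_{j=i}^3Y^jH^{n-j}$. If $\omega(\eta)$ is a Schwartz function vanishing to order $j\le2$ at $0$, then $g\mapsto\omega g$ maps $H^{n-j-1/2}(\RR)$ to $\HH^n$.

{\rm(ii)} $\mathcal F^0$ is a Banach algebra.

{\rm(iii)} The Dirichlet inverse of $\frac14-\Delta$ maps $\HH^n_\sigma$ to $\HH^{n+2}_\sigma$. Hence the Dirichlet inverse $G$ of $-\Delta-\partial_\eta$ maps $e^{-\eta/2}\HH^n_\sigma$ to $e^{-\eta/2}\HH^{n+2}_\sigma$.
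\end{lemma}
\begin{proof}
(i) The first claim is the trace theorem for each summand. The second follows by repeated use of Hardy's inequality, which says that an element of $H^n$ with zero trace lies in $YH^{n-1}$. For the third, let $\tilde g\in H^{n-j}$ extend $g$, and note that $(g-\tilde g)/\eta=-\int_0^1\partial_\eta\tilde g(x,\theta\eta)\dd\theta\in H^{n-j-1}$.

In particular every $F\in\HH^n$ has a canonical decomposition $F=F_0+Y^3F_3$, with $F_0\in H^n$ and $F_3\in H^{n-3}$. Here $F_0$ is the standard extension of the three traces of $F$, given by real even Fourier multipliers in $x$ that do not depend on $n$.

(ii) The canonical decomposition gives $\|FF'\|_{\HH^s}\lesssim\|F\|_{\HH^s}\|F'\|_{\HH^{s-1}}+\|F\|_{\HH^{s-1}}\|F'\|_{\HH^s}$. This controls the term $l=I$, since $\mathcal F^0\subset L^\infty_t\HH^{s-1}$. Multiplying summands, we also see that for $n'\ge5$ the space $\HH^{n'}$ acts on every $\HH^n_\sigma$ that contains it. We apply this to $\partial_t^{i}F\,\partial_t^{i'}F'$ with $i\le i'$ and $i'\geq1$, placing the first factor in $L^\infty_t\HH^{s-i-1}$.

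(iii) If $F\in H^{n-\sigma}$ and $w=(\frac14-\Delta)^{-1}F$, then $(\frac14-\Delta)(Y^\sigma w)-Y^\sigma F\in\HH^n_{\sigma-1}$. We conclude by induction on $\sigma$, and then conjugate by $e^{\eta/2}$.
\end{proof}

Let $c(t,x)$ be a function on $\RR^2$ with $\|c-1\|_{C^{2s}}$ small, depending only on $s$. Put
\[
\T=c^{-1}\partial_t+Y\partial_\eta,\qquad\K\zeta=-\partial_x^2G(Y'\zeta).
\]

\begin{lemma}\label{energy}
Let $0\le n\le s+2$ and $j\in\{1,2,3\}$. The equations $(\T+jY')\zeta=F$ and $(\T+jY'+\K)\zeta=F$ are uniformly exponentially stable in $H^n_+$. For $n\ge1$, so is $(\T+\K)\zeta=F$ in $\{\zeta\in H^n_+:\tr_0\zeta=0\}$. In particular, in these spaces each equation has a unique solution on $\RR_t$ with $\|\zeta\|_{L^2_t\cap L^\infty_t}\lesssim\|F\|_{L^2_t}$, and this solution depends only on the past of $F$.
\end{lemma}
\begin{proof}
Let first $c=1$. We take the Fourier transform in $x$, with frequency $k$, and use the norm $\|\cdot\|$ and the real scalar product of $L^2(e^{-\eta}\dd\eta)$. Since $Y+Y'=1$,
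\begin{equation}\label{tr}
\langle(Y\partial_\eta+jY')\zeta,\zeta\rangle\ge\tfrac12\|\zeta\|^2\qquad(j\ge1).
\end{equation}
Let $w=G(Y'\zeta)$, so that $w''+w'-k^2w=-e^{-\eta}\zeta$ and $w(0)=0$. Then $\langle\K\zeta,\zeta\rangle=k^2\int(|w'|^2+k^2|w|^2)\dd\eta\ge0$. For $j\ge1$ this gives the decay of all tangential derivatives.

Consider the last equation, and put $p=\zeta'$. It solves $(\T+Y')p+k^2w'=F'$. Since $\zeta(0)=0$, we have $\|\zeta\|\le2\|p\|$. Therefore
\[
\int e^\eta(|w'|^2+k^2|w|^2)=\operatorname{Re}\int\zeta\bar w\le k^{-2}\|p\|^2+k^2\int e^\eta|w|^2,
\qquad\text{so}\qquad k^2\int e^\eta|w'|^2\le\|p\|^2 .
\]
Next, $e^{-\eta}p=-(\partial_\eta+1)(w''+w'-k^2w)$ and $w''(0)=-w'(0)$. Integration by parts gives
\begin{equation}\label{id}
\langle k^2w',p\rangle=k^2\int\big(|w''|^2+(k^2-1)|w'|^2\big)\dd\eta .
\end{equation}
Expanding $\int|w''+\frac23\eta w'|^2\ge0$ and using $1+\eta^2\le e^\eta$, we get
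\[
\int(|w'|^2-|w''|^2)\le\int\big(\tfrac13+\tfrac49\eta^2\big)|w'|^2\le\tfrac49\int e^\eta|w'|^2 .
\]
So \eqref{id} is at least $-\frac49\|p\|^2$. As $\frac49<\frac12$, inequality \eqref{tr} gives the decay of $\partial_x^ap$ for $a\le n-1$. Identity \eqref{id} also gives $\|kw''\|+\|kw'\|\lesssim\|p\|$. Writing the equation as $(\T+Y')\zeta=F-w''-w'$, we then control $\partial_x^a\zeta$ for all $a\le n$ by \eqref{tr}.

In all cases, each remaining derivative $\partial_x^a\partial_\eta^l\zeta$ solves an equation with operator $\T+(j+l)Y'$, where $j=0$ in the last case. By the equation for $w$, its source is bounded by $F$ and by derivatives of $\zeta$ of order at most $n$ with fewer than $l$ normal derivatives. Add all these inequalities, in the order obtained, with rapidly decreasing weights. The result is a strict Lyapunov functional equivalent to $\|\zeta\|^2_{H^n_+}$.

For general $c$ we multiply the equation by $c$ and use the same functional. After an integration by parts in the transport term, the new terms are $O(\|c-1\|_{C^{2s}})\|\zeta\|^2_{H^n_+}$.
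\end{proof}

For a scale of spaces $E^n$ we write
\[
[F]_{E^n}=\sup_t\|F\|_{E^n}+\sum_{i=0}^{I+1}\|\partial_t^iF\|_{L^2_tE^{n-i}} .
\]
We abbreviate $[g]_\pm=[g]_{H^{s\pm1/2}(\RR)}$, $[f,F]=[f]_{\HH^{s+2}_+}+[F]_{\HH^s_-}$ and $[\xi,v]'=[\xi]_{\HH^{s+2}_+}+[v]_{\HH^{s+2}_-}$. The functions $f,\xi,v$ always vanish on the wall. The linearization about the exponential layer will be
\[
\LL_0(\xi,v)=\big((\T-Y')\xi-v,\ -\Delta v-v_\eta-Y'q[\xi]\big),\qquad q[\xi]=-\xi_{\eta\eta}-\xi_\eta .
\]

\begin{lemma}\label{model}
{\rm(i)} If $\T\xi=f$, then $\|\xi\|_{(L^2_t\cap L^\infty_t)\HH^{s+2}_+}\lesssim\|f\|_{L^2_t\HH^{s+2}_+}$.

{\rm(ii)} If $\tr_0(F+q[f])=0$, there are $\xi,v,g$, linear in $(f,F)$, such that
\[
\LL_0(\xi,v)=(f-Yg,F),\qquad\tr_1\xi=\tr_2\xi=0,\qquad[\xi,v]'+[g]_+\lesssim[f,F].
\]

{\rm(iii)} There are Fourier multipliers $\Xi,\Sigma,N$ in $x$ such that, for every function $\psi(t,x)$,
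\[
\LL_0(\Xi\psi,\Sigma\psi)=(c^{-1}\Xi\psi_t-YN\psi,\,0),\quad\tr_1\Xi\psi=0,\quad\tr_2\Xi\psi=-\psi,\quad[\Xi\psi,\Sigma\psi]'\lesssim[\psi]_- .
\]
The symbol $N(k)$ is real and $|N(k)|\sim\langle k\rangle^{-1}$.
\end{lemma}
\begin{proof}
(i) Write $f=\sum_{j\ge1}Y^jf_j$ by Lemma \ref{spaces}. Then use $\T Y^j=Y^j(\T+jY')$ and Lemma \ref{energy}.

(ii) We first solve
\begin{equation}\label{qeq}
(\T+\K)q=F+q[f]+\partial_x^2GF,\qquad\tr_0q=0,
\end{equation}
in $\HH^s_+$. The source has zero trace. For a summand $Y^jF_j$ with $j\ge1$, take $Y^j\zeta$, where $(\T+jY'+\K)\zeta=F_j$. The error $[\K,Y^j]\zeta$ has zero trace, and it lies in $e^{\eta/2}\HH^s_{j-1}$ by the proof of Lemma \ref{spaces}(iii). After three such steps the source is in $H^s_+$, and the last case of Lemma \ref{energy} applies.

Put $v=G(Y'q+F)$ and $g=\tr_1(v+f)$. The function $v+f-Yg\in\HH^{s+2}_+$ has two vanishing traces. Since $(\T-Y')Y^j=Y^j(\T+(j-1)Y')$, we can solve $(\T-Y')\xi=v+f-Yg$ with $\xi\in Y^2H^s_++Y^3H_+^{s-1}$. A direct computation gives $q[(\T-Y')\xi]=(\T+Y')q[\xi]$ and $q[Y]=0$. Together with \eqref{qeq}, these give $(\T+Y')(q[\xi]-q)=0$. Hence $q[\xi]=q$, which proves the identities. The time derivatives are estimated from the equations.

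(iii) By exponential stability, the construction in (ii) also solves the time-independent problem, with any $n\in[3,s]$ in place of $s$. With canonical decompositions, it consists of real even Fourier multipliers. Apply it to $(\frac12Y^2Y'\psi,(Y')^3\psi)$, which is $-\LL_0(-\frac12Y^2\psi,0)$ for time-independent $\psi$. Put $\Xi\psi=\xi-\frac12Y^2\psi$, $\Sigma\psi=v$ and $N\psi=g$. Only the lower bound on $|N|$ remains.

The symbols $q$ of $q[\Xi\,\cdot\,]$ and $v$ of $\Sigma$ solve
\[
Yq'=-k^2v,\qquad(e^\eta v')'=k^2e^\eta v-q,\qquad q(0)=1,\quad v(0)=0,\quad v'(0)=N(k).
\]
Suppose $\langle k\rangle|N|\le1$. For $\langle k\rangle\eta\le1$, Gronwall's inequality gives $q=1+O(\langle k\rangle\eta)$ and $v''=-1+O(|N|+\langle k\rangle\eta)$. If $\langle k\rangle|N|$ were smaller than a suitable absolute constant, there would be a point where $v<0$, $v'<0$ and $q>0$. These signs persist for larger $\eta$, which contradicts $v\in e^{-\eta/2}L^2$.
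\end{proof}

\section{Blow-up}
We place the blow-up at $t=0$, $\xx_*=0$, with inner normal $(0,1)$, and put $\tau=-t$. By the Riemann mapping and Kellogg--Warschawski theorems, there is a conformal map $\Psi$ from a half-disc in $\{x_2>0\}$ onto a neighbourhood of $\xx_*$ in $\Omega$. It is smooth up to the boundary, and $\Psi(0)=0$, $\Psi'(0)=1$. In Sections \ref{s1} and \ref{s2} we work in this half-disc, with the flat operators $\nabla$ and $\Delta$. For $b>0$ put
\[
\ee=(b,1),\qquad x=x_1-bx_2,\qquad y=x_2,\qquad\text{so that}\quad\partial_1=\partial_x,\quad\partial_2=\partial_y-b\partial_x,\quad\ee\cdot\nabla=\partial_y .
\]
We take the constant $\beta$, the distance $d\sim\tau+|x|^{1/(1-\e)}$, the function $\Phi^0$ and the notion of symbol from the Appendix, with $x$ replaced by $x/b$. Thus $\Phi^0$ solves \eqref{red}. Put
\[
W_0=\partial_\tau\Phi^0\sim d^{-1-\e},\qquad\alpha=d^{-\e},\qquad\ell=\ln^2d,\qquad\varrho=(\tau^2+|\xx|^2)^{1/2}.
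\]
In exponents such as $C\e$ and $C\sqrt\e$, the constant $C$ depends only on $I$. We fix $\e$ so small that $C\e<\sqrt\e/10$ and $C\sqrt\e<\beta/10$ for all such constants. We then choose $b$ small. The lifespan $\tau_0$ is chosen last.

\subsection{The approximate solution}\label{s1}
A function $M$ with $M_y>0$ and $M|_{y=0}=0$ defines a height $\mathsf H=M_y$ and a velocity $U\ee$, where $U=M_\tau/M_y$. They satisfy the continuity equation and the no-slip condition. Put
\[
\phi=\ln\mathsf H,\qquad D=\partial_t+U\partial_y,\qquad\hat L=\Delta+\nabla\phi\cdot\nabla,\qquad\R=-\hat LU .
\]
The continuity equation gives
\begin{equation}\label{cont}
DM=0,\qquad D\phi=-U_y,\qquad D\phi_y=-U_{yy}-\phi_yU_y .
\end{equation}
On the wall, $\hat LU=U_{yy}-2bU_{xy}+(\phi_y-b\phi_x)U_y$. We obtain the exact identity
\begin{equation}\label{wall}
\R=\partial_t(\phi_y-2b\phi_x)-b\,\phi_x\phi_t\qquad\text{on }y=0 .
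\end{equation}

We call $\{0\le W_0y\le10\ell\}$, for small $d$, the \emph{layer}. Let $\A^j$ be the set of functions on the layer all of whose derivatives with respect to $d\,\partial_\tau$, $d^{1-\e}\partial_x$ and $W_0^{-1}\partial_y$ are $O(d^{j\e-\e'})$ for every $\e'>0$. Then $\A^i\A^j\subset\A^{i+j}$, $\Phi^0\in\A^{-1}$ and $W_0y\in\A^0$.

\begin{proposition}\label{approx}
Let $J=\lceil3\beta/\e\rceil$. There are $\Phi(\tau,x)\in\Phi^0+\A^0$ and $\Pi\in\A^1$ with $\Pi|_{y=0}=0$ such that the flow defined near the singular point by
\[
M=e^{\Phi(\tau+y,x)}-e^{\Phi(\tau,x)}(1+\Pi)\,\chi\big(W_0y/(4\ell)\big)
\]
satisfies $\R\in W_0^2\A^J$ in the layer, and $U=1$ outside it.
\end{proposition}
\begin{proof}
\textbf{First Step: Structure of the Residual.}
We omit the cutoff for now. Put $W=\Phi_\tau(\tau,x)$, $W_+=\Phi_\tau(\tau+y,x)$ and $\eta_0=\Phi(\tau+y,x)-\Phi(\tau,x)\in W_0y+\A^1$. Then
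\begin{equation}\label{HU}
\mathsf H=e^{\Phi(\tau+y,x)}(W_+-e^{-\eta_0}\Pi_y),\qquad1-U=e^{-\eta_0}\,\frac{W(1+\Pi)+\Pi_\tau-\Pi_y}{W_+-e^{-\eta_0}\Pi_y}.
\end{equation}
Hence $\mathsf R=e^{\eta_0}W^{-2}\R$ is a smooth function of $e^{-\eta_0}\in[0,1]$ and of a vector $\mathbf s\in\A^1$. The entries of $\mathbf s$ are $W_+/W-1$, the functions $W^{-|a|}\partial^a\Pi$ with $|a|\le3$, and the functions $W^{-|a|}\partial^a\Phi$ at $(\tau,x)$ and $(\tau+y,x)$, with $1\le|a|\le3$ and $\partial^a\ne\partial_\tau$.

If $\Phi=W\tau$ with $W$ constant, and $\Pi$ depends only on $\zeta=Wy$, then $\R=U\phi_{yy}$ by \eqref{cont}. So $\mathsf R$ vanishes at $\mathbf s=0$, and therefore $\mathsf R\in\A^1$ in general. Derivatives in $\tau$ and $x$ gain at least one order. The same special case thus shows that adding $\Pi'\in\A^j$ to $\Pi$ changes $\mathsf R$ by
\begin{equation}\label{dPi}
(e^\zeta-1)\,\partial_\zeta^2\varphi\pmod{\A^{j+1}},\qquad\text{where }\zeta=W_0y,\quad\varphi=-e^{-\zeta}\partial_\zeta\Pi' .
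\end{equation}
Adding $\Phi'\in\A^{j-2}$ to $\Phi$, with $j\ge2$, changes $e^{-\eta_0}$ by $\A^{j-1}$ and $\mathbf s$ by $\A^j$. It therefore changes $\mathsf R$ by $\A^j$. By \eqref{wall} and \eqref{HU},
\[
\mathsf R|_{y=0}=W^{-1}(b\Phi_x-\partial_\tau\ln\Phi_\tau)+\A^2,
\]
and the last term changes only by $\A^{j+1}$. So $\mathsf R|_{y=0}$ changes by $W_0^{-1}\mathcal P\Phi'$ modulo $\A^{j+1}$, where $\mathcal P=b\partial_x-\partial_\tau W_0^{-1}\partial_\tau$.

\textbf{Second Step: Induction.}
Start with $\Phi=\Phi^0$ and $\Pi=0$. Suppose that $\mathsf R\in\A^j$, where $1\le j<J$. If $j=1$, then $\mathsf R|_{y=0}\in\A^{2}$ by \eqref{red}. If $j\ge2$, we cut off $W_0\mathsf R|_{y=0}$ to small $d$ and solve $\mathcal P\Phi'=-W_0\mathsf R|_{y=0}$ with $\Phi'\in\A^{j-2}$, by Proposition \ref{app}. In both cases we now have $\mathsf R\in\A^j$ and $\mathsf R|_{y=0}\in\A^{j+1}$.

Integrate $\partial_\zeta^2\varphi=-(\mathsf R-\mathsf R|_{y=0})/(e^\zeta-1)$ twice from $\zeta=10\ell$. This gives $\varphi\in e^{-\zeta}\A^j$. By \eqref{dPi}, the correction $\Pi'=-\int_0^\zeta e^{\zeta'}\varphi\dd\zeta'\in\A^j$ leads to $\mathsf R\in\A^{j+1}$.

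Finally, the cutoff acts where $e^{-\eta_0}\le e^{-3\ell}$, which is smaller than every power of $d$.
\end{proof}

We fix this flow and define the normal coordinate $\eta$ by $M=e^{\Phi(\tau,x)}(e^\eta-1)$. Since $DM=0$, in the coordinates $(t,x,\eta)$ we have exactly
\begin{equation}\label{D}
D=\partial_t+W(t,x)\,Y(\eta)\,\partial_\eta .
\end{equation}
By \eqref{HU}, for $\eta\le3\ell$,
\begin{equation}\label{shape}
\eta=Wy+\A^1,\qquad U=Y(1+e^{-\eta}\A^1),\qquad\phi=\Phi(\tau+y,x)+\ln W_++e^{-\eta}\A^1 .
\end{equation}
For $\eta\ge\ell/2$, the functions $1-U$ and $\phi-\Phi(\tau+y,x)-\ln W_+$ are $O(\varrho^\infty)$ with all their derivatives.

\subsection{The linear problem in the layer}\label{s2}
Displacing the particles by $\ee\,\xi/W$ changes $\phi$, to first order, by $\varphi=-\mathsf H^{-1}\partial_y(\mathsf H\xi/W)$, and it changes $U$ by $(D-U_y)(\xi/W)$. We therefore define
\[
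\LL(\xi,v)=\big((D-U_y)(\xi/W)-v,\ -W^{-2}(\hat Lv+\nabla\varphi\cdot\nabla U)\big).
\]
Take a partition of unity $\sum\chi_j^2=1$ on $\{\tau\ge0,\ d>0\}$, with bounded overlap, subordinate to boxes $|\tau-\tau_j|\le b\,d_j$, $|x-x_j|\le b^2d_j^{1-\e}$. The index $j$ on $d,W,\alpha$ denotes the value at the centre of the box. On box $j$, the norms of Section 2 are taken in the variables $\tilde t=W_jt$, $\tilde x=W_jx$ and $\eta$.

\begin{proposition}\label{layer}
Let $b$, and then $d_*$, be small enough. Put $\chi_*=\chi(d/d_*)\chi(\eta/\ell)$. There is a linear map $F\mapsto(\xi,v)$, defined for $F$ supported in $\operatorname{supp}\chi_*$, such that $\LL(\xi,v)=(0,F)$ on $\{\chi_*=1\}$ and, for all $|\gamma|\le2\beta$,
\[
\sup_{d_j\le4d_*}d_j^{-\gamma}\alpha_j^{-1}[\chi_j\chi_*\xi,\chi_j\chi_*v]'\lesssim\sup_jd_j^{-\gamma}\alpha_j[0,\chi_jF].
\]
\end{proposition}
\begin{proof}
We will choose $b$, a small $\kappa$, a large $K\ge1/\kappa$ and $d_*$, in this order. In this proof $C$ is independent of these four numbers, $C_b$ may depend on $b$, and $o(1)$ refers to $d_*\to0$.

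\textbf{First Step: Three Properties of $\LL$.}
On box $j$ we define $\LL_0$ using an extension $c_j$ of $W/W_j$ with $\|c_j-1\|_{C^{2s}}\le Cb$. By \eqref{D}, $\LL$ and $\LL_0$ have the same transport operator. By \eqref{shape}, $\LL-\LL_0$ consists of terms with coefficients in $\A^1$, and of terms with coefficients $O(b)$ that contain $\partial_{\tilde x}$. In the second component, every term in $\xi$ carries a factor $e^{-\eta}$. Hence
\begin{equation}\label{pert}
[\chi_j\chi_*(\LL-\LL_0)(\xi,v)]\le(Cb+o(1))\,[\xi,v]' .
\end{equation}
Note also that $\partial_{\tilde t}\chi_j=O(C_b\alpha_j^{-1})$ and $\partial_{\tilde x}\chi_j=O(C_b\alpha_j^{-2})$.

Next, let $\xi_*=-WM/\mathsf H=-Y(1+\A^1)$. For $\xi=\vartheta(t,x)\xi_*$ we have $\varphi=\vartheta$, and \eqref{cont} gives
\begin{equation}\label{gauge}
\LL(\vartheta\xi_*,0)=\big(W^{-1}\vartheta_t\,\xi_*,\ (b+\A^1)e^{-\eta}W^{-1}\vartheta_x\big).
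\end{equation}
Only derivatives of $\vartheta$ appear here.

Finally, let $A=-\phi_t|_{y=0}=W(1+\A^1)$ and $\Gamma(f,F)=(AW)^{-1}(W^2F-\hat Lf)|_{y=0}$. Then $AW\,\Gamma\LL(\xi,v)$ is the first variation of $\R|_{y=0}$. If $\varphi=\vartheta$ and $\varphi_y-2b\varphi_x=A\psi$ on the wall, the linearization of \eqref{wall} reads
\begin{equation}\label{Gam}
\Gamma\LL(\xi,v)=W^{-1}\Big(\psi_t+b\vartheta_x+\frac{A_t}A\psi-\frac{b\phi_x}A\vartheta_t\Big).
\end{equation}
By \eqref{red}, both $A_t/A$ and $-b\phi_x$ equal $\partial_t\ln W_0+W\A^2$, which is $O(W/\alpha)$.

For pairs supported in $\operatorname{supp}\chi_*$ we use the norm
\[
\|(f,F)\|_\gamma=\sup_jd_j^{-\gamma}\big([\chi_jf,\chi_jF]+\kappa\alpha_j[\chi_j\Gamma(f,F)]_-\big).
\]
Let $\|(f,F)\|_\gamma=1$. We construct $(\xi,v)$, linearly and independently of $\gamma$, such that
\begin{equation}\label{half}
\|\chi_*((f,F)-\LL(\xi,v))\|_\gamma\le\tfrac12,\qquad[\chi_j\chi_*\xi,\chi_j\chi_*v]'\lesssim\alpha_jd_j^\gamma .
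\end{equation}
The proposition then follows by a Neumann series. We omit the factor $d_j^\gamma$ from all bounds on box $j$.

\textbf{Second Step: The Damped Part.}
Extend $\chi_j(f,F)$ and $\tilde g_j=c_j\chi_j\Gamma(f,F)$ across $\tau=0$ by a bounded extension operator in time. The trace $\tr_0(\chi_jF+q[\chi_jf])$ differs from $\chi_j\Gamma(f,F)=o(1)$ by at most $Cb+o(1)$ in $[\,\cdot\,]_-$. Subtract $e^{-\eta}$ times this trace from $\chi_jF$ and apply Lemma \ref{model}(ii). We obtain $\xi_j,v_j,g_j$ with $[\xi_j,v_j]'+[g_j]_+\le C$, $\tr_1\xi_j=\tr_2\xi_j=0$, and
\[
[\LL_0(\xi_j,v_j)-(\chi_jf-Yg_j,\chi_jF)]\le Cb+o(1).
\]

\textbf{Third Step: High Frequencies on the Wall.}
Let $(\omega,k)$ be dual to $(\tilde t,\tilde x)$, and put $\mu^2=\omega^2+b|k|/\langle k\rangle$. Split $g_j$ and $\tilde g_j$ into the parts ``hi'' and ``lo'' with frequencies $\mu\ge K/\alpha_j$ and $\mu<K/\alpha_j$. We solve
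\begin{equation}\label{hi}
\partial_{\tilde t}\vartheta_j+N\psi_j=-g_j^\hi,\qquad\partial_{\tilde t}\psi_j+b\,\partial_{\tilde x}\vartheta_j=\tilde g_j^\hi
\end{equation}
by the Fourier transform in both variables. The determinant is $-\omega^2-ibkN(k)$. Since $N$ is real and $|N|\sim\langle k\rangle^{-1}$, its modulus is comparable to $\mu^2$. Thus
\[
\mu|\hat\vartheta_j|+\langle k\rangle^{-1}|\hat\psi_j|\le C|\hat g_j^\hi|+C\mu^{-1}\langle k\rangle^{-1}|\hat{\tilde g}_j^\hi| .
\]
Using $K\kappa\ge1$, we get
\begin{equation}\label{hiest}
[\partial_{\tilde t}\vartheta_j]_++\frac K{\alpha_j}[\vartheta_j]_++\sqrt b\,[\partial_{\tilde x}\vartheta_j]_-+[\psi_j]_-\le C,\qquad[\partial_{\tilde t}\psi_j]_-\le C\sqrt b+o(1).
\end{equation}
The suprema in time are controlled by $H^1(\RR)\subset L^\infty(\RR)$ for $\vartheta_j$, $\psi_j$ and the low frequency parts, and then by \eqref{hi} for the time derivatives.

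\textbf{Fourth Step: Low Frequencies on the Wall.}
These frequencies satisfy $|\omega|\lesssim\alpha_j^{-1}$ and $|k|\lesssim\alpha_j^{-2}$. By Bernstein's inequality, $g^\lo=\sum\chi_jg_j^\lo$ and $\tilde g^\lo=\sum\chi_jc_j^{-1}\tilde g_j^\lo$ are symbols of degrees $\gamma+\frac32\e$ and $\gamma+\frac52\e$. We solve
\begin{equation}\label{lo}
W_0^{-1}\vartheta^\lo_t+\psi^\lo=-g^\lo,\qquad\psi_t^\lo+b\vartheta_x^\lo=W_0\tilde g^\lo+g^\lo\partial_t\ln W_0 .
\end{equation}
Eliminating $\psi^\lo$ prescribes $\mathcal P\vartheta^\lo$. By Proposition \ref{app}, there is a solution for which $\vartheta^\lo$ and $\psi^\lo$ are symbols of degrees $\gamma+\frac12\e$ and $\gamma+\frac32\e$. On box $j$ their norms are therefore $O(\alpha_j)$ and $O(1)$. Each $\partial_{\tilde t}$ gains $\alpha_j^{-1}$ and each $\partial_{\tilde x}$ gains $\alpha_j^{-2}$. The constants in this step depend on $b,\kappa,K$, but not on $d_*$.

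\textbf{Fifth Step: The Residual.}
Put $\vartheta=\vartheta^\lo+\sum\chi_j\vartheta_j$, $\psi=\psi^\lo+\sum\chi_j\psi_j$, and
\begin{align*}
\xi&=\vartheta\xi_*+(Y-\eta)\psi^\lo+\sum\chi_j(\xi_j+\Xi\psi_j)-\tfrac12Y^2\psi^c,\\
v&=\eta e^{-\eta}\psi^\lo+\sum\chi_j(v_j+\Sigma\psi_j).
\end{align*}
On the wall, $\varphi=\vartheta$ and $\varphi_y=\eta_y^2W^{-1}(\psi+\psi^c)$. We choose $\psi^c$ so that $\varphi_y-2b\varphi_x=A\psi$ exactly. Then $\psi^c=\A^1\psi+(2b+\A^1)W^{-1}\vartheta_x$. By \eqref{hiest}, both $\psi^c$ and $\partial_{\tilde t}\psi^c$ are bounded by $C\sqrt b+o(1)$ in $[\,\cdot\,]_-$.

We have $\LL_0(Y-\eta,\eta e^{-\eta})=(-Y,0)$. Combining this with Lemmas \ref{spaces}(i) and \ref{model}(iii) and with \eqref{pert}, \eqref{gauge}, \eqref{hiest}, we find that $\LL(\xi,v)$ equals
\[
(f,F)-\Big(Y\Big\{W_0^{-1}\vartheta_t^\lo+\psi^\lo+\sum\chi_j(g_j+\partial_{\tilde t}\vartheta_j+N\psi_j)\Big\},\,0\Big)
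\]
up to an error of size $C\sqrt b+C_b/K+o(1)$ in $[\,\cdot\,,\cdot\,]$. The term $C_b/K$ comes from $\vartheta_j\partial_{\tilde t}\chi_j$. Every error involving the low frequency functions has a coefficient in $\A^1$ or an additional gain from a derivative, so it is $o(1)$. The expression in braces vanishes by \eqref{hi} and \eqref{lo}.

The trace $\Gamma\LL(\xi,v)$ is given exactly by \eqref{Gam}. By \eqref{lo}, the low frequency functions contribute $\tilde g^\lo+o(\alpha_j^{-1})$. By \eqref{hi} and \eqref{hiest}, the others contribute $\sum\chi_jc_j^{-1}\tilde g_j^\hi+O(C_b\alpha_j^{-1})$. The main terms add up to $\Gamma(f,F)$. Commuting $\Gamma$ with $\chi_*$ costs $O(C_b\alpha_j^{-2})$.

Thus the residual in \eqref{half} has norm at most $C\sqrt b+C_b\kappa+C_b/K+o(1)$, which is less than $\frac12$ with our order of choices. The second bound in \eqref{half} follows from the same estimates.
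\end{proof}

\subsection{The linear problem in $\Omega$}
Put $\jmath=|\Psi'|^2$. The height $\mathsf H/\jmath$ and the velocity $\Psi'\ee\,U$ (a complex product) solve the continuity equation in $\Omega$ near the singular point, and their material derivative is $D$. Let $\mathbf m$ be their product. Since $-\Phi\sim d^{-\e}$, the height is $O(\varrho^\infty)$ with all its derivatives.

For small $r_0$, a logarithmic cutoff between the radii $2r_0$ and $\sqrt{r_0}$ gives a smooth function $h_*$ on $\overline\Omega$ with the following properties. It is positive except at $0$, it equals $(\mathsf H/\jmath)|_{\tau=0}$ for $|\xx|\le2r_0$, and $\|h_*-1\|_{H^1}\to0$ as $r_0\to0$. Put
\[
\bar h=h_*+\int_0^\tau\Div\big(\chi(|\xx|/r_0)\mathbf m\big)\dd\tau',\qquad\bar u=\chi(|\xx|/r_0)\,\mathbf m/\bar h .
\]
For small $\tau>0$ this is a smooth solution of the continuity equation in $\Omega$, with $\bar h>0$ and $\bar u|_{\partial\Omega}=0$. It agrees with the previous flow for $|\xx|\le r_0$. We fix $r_0$ so that
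\begin{equation}\label{small}
\|\bar h-1\|_{H^1}+\|\bar u\|_{L^2}<\delta/2\qquad\text{for all small }\tau .
\end{equation}
From now on $D=\partial_t+\bar u\cdot\nabla$.

Let $\xi$ be a vector field that vanishes on $\partial\Omega$ and has a small gradient. Then $X=\xx+\xi$ is a diffeomorphism of $\overline\Omega$. With $\mathsf A=\nabla X$, the formulas
\begin{equation}\label{push}
h\circ X=\bar h/\det\mathsf A,\qquad u\circ X=DX=\bar u+D\xi
\end{equation}
define a solution of the continuity equation that satisfies the no-slip condition. By Piola's identity, \eqref{sw1} holds if and only if
\[
\mathcal E(\xi):=D^2X-\bar h^{-1}\Div\big(\bar h\,\nabla(DX)\,\mathsf A^{-1}\mathsf A^{-T}\big)+\mathsf A^{-T}\nabla(\bar h/\det\mathsf A)=0 .
\]
Apart from the pressure, the linear part of $\mathcal E$ is $PD\xi+B\xi$, where
\[
P=D-\Delta-\nabla\ln\bar h\cdot\nabla,\qquad B\xi=\bar h^{-1}\Div\big(\bar h\,\nabla\bar u\,(\nabla\xi+\nabla\xi^T)\big).
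\]
Let $\bar U=\chi(2|\xx|/r_0)U$. By Proposition \ref{approx}, for space-time derivatives of order $|a|\le3s$,
\begin{equation}\label{coef}
|\partial^a\bar u|+|\partial^a\ln\bar h|\lesssim\varrho^{-|a|-C\e},\qquad|\partial^a\mathcal E(0)|+|\partial^aP\bar U|\lesssim\varrho^{3\beta-2-|a|-C\e}.
\end{equation}
Indeed, inertia, pressure and the derivatives of $\Psi'$ contribute only $\varrho^{-1-|a|-C\e}$ to the second bound.

Put $\varrho_1=\min\{\varrho,\tau_0\}$, $\varrho_2=\min\{\varrho,\tau_0^{1/2}\}$ and $\chi_0=\chi(\tau/\tau_0)$. We write $\lessapprox$ for an inequality up to a factor $O(\varrho_1^{-C\e})$, and $o(1)$ now refers to $\tau_0\to0$.

To each point $(\tau',\xx')\ne(0,0)$ with $0\le\tau'\le6\tau_0$ we attach the cylinder $Q=\{0<\tau-\tau'<\varrho_1/10,\ |\xx-\xx'|<\varrho_2/10\}$ in $\Omega$. We rescale it to unit size and flatten the wall. We denote by $\|\cdot\|_Q$ and $\|\cdot\|_{Q,2}$ the resulting restriction norms of $\mathcal F^0$ and $\mathcal F^2$. Away from the wall, $\HH^n_\sigma$ means $H^{n-\sigma}$. On the rescaled cylinder, $\varrho_2^2P$ is $\theta\partial_t-\Delta$ plus a drift of size $\lessapprox1$, where $\theta=\varrho_2^2/\varrho_1\le1$. For $F$ supported in $\{\tau\le2\tau_0\}$ we put
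\[
\|F\|=\sup_Q\varrho_1^{-\beta}\varrho_2^2\,\|F\|_Q .
\]
By \eqref{coef},
\begin{equation}\label{res}
\|\chi_0\mathcal E(0)\|+\|\chi_0P\bar U\|\lesssim\tau_0^{\beta/4}.
\end{equation}

A cylinder defined with $\varrho$ in place of both $\varrho_1$ and $\varrho_2$ is called \emph{round}. In the layer, passing between norms on round cylinders and norms on boxes costs a factor $\varrho^{-C\e}$. We write $D^{-1}$ for integration along trajectories from the past.

\begin{lemma}\label{trans}
Let $w$ vanish on the wall and be supported in a small fixed neighbourhood of the singular point. Suppose that its $L^2_t\HH^{s+2}$ norm on round cylinders is at most $\varrho^\gamma$, where $|\gamma|\le1$. Then the $L^\infty_t\HH^{s+2}$ norm of $\xi=D^{-1}w$ on round cylinders is $O(\varrho^{1+\gamma-C\e})$.
\end{lemma}
\begin{proof}
By \eqref{D}, replacing $w$ by $\chi(\eta/4)w$ does not change $\xi$ on $\{\eta\le4\}$. After this replacement, apply Lemma \ref{model}(i) to $\chi_j\xi$ on $\{\tau\ge\tau'\}$, where $\tau'>0$, and take the weighted supremum over $j$. The commutator $\partial_{\tilde t}\chi_j=O(\alpha_j^{-1})$ is absorbed. Letting $\tau'\to0$, we obtain the bound on $\{\eta\le4\}$.

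The function $(1-\chi(\eta))\xi$ is the integral along trajectories of $(1-\chi(\eta))w-WY\chi'(\eta)\xi$, which is supported in $\{\eta\ge1\}$. In this region $U\sim1$. So $\varrho$ stays comparable along a trajectory, and the time spent there is $O(\varrho)$. The trajectories are the level curves of $\ln M$ at fixed $x$. Here $\partial_y\ln M\gtrsim\varrho^{-1}$ and $|\partial^a\ln M|\lesssim\varrho^{-|a|-C\e}$, so the rescaled flow maps and their inverses have derivatives $O(\varrho^{-C\e})$. The bound follows by integration.
\end{proof}

\begin{proposition}\label{para}
There is a linear map $F\mapsto u_1$ such that $u_1=0$ on $\partial\Omega$ and for $\tau\ge4\tau_0$, and
\[
\|u_1\|_{Q,2}\lessapprox\varrho_1^\beta\|F\|,\qquad\|\chi_0(Pu_1-F)\|\le o(1)\|F\| .
\]
\end{proposition}
\begin{proof}
We may assume that $F$ is scalar and that $\|F\|=1$. Let $u^0$ be the forward solution of $Pu^0=F$ with zero initial and boundary values.

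Put $r=d(\tau+y,x)$ near the singular point, and extend $r$ as a smooth positive function elsewhere. Then $r\lesssim\varrho\lesssim r^{1-\e}$. Near the singular point, $\partial_2r\sim1$, $\partial_1r=O(r^\e)$, and $\partial_2\ln\bar h\sim W_+\sim r^{-1-\e}$. The drift therefore dominates, and for each $p>0$ and small $\tau_0$,
\begin{equation}\label{bar}
(P+\tau_0^{-1})r^{-p}\gtrsim\Lambda r^{-p},\qquad\Lambda:=\tau_0^{-1}+r^{-2-\e}\gtrsim\varrho_2^{-2}.
\end{equation}
Taking $p=\e$, the maximum principle gives $|u^0|\lessapprox\tau_0^\beta$.

\textbf{First Step: An $L^2$ Estimate.}
Let $w$ have zero initial and boundary values, and let $p>\frac12$. We claim that, on rescaled cylinders,
\begin{equation}\label{L2}
\|Pw\|_{L^2(Q)}\le\varrho_1^{-p}\varrho_2^{-2}\ \text{ for all }Q\quad\Longrightarrow\quad\|w\|_{L^2_tH^2(Q)}\lessapprox\varrho_1^{-p}.
\end{equation}
By the local energy estimates, which are uniform in $\theta\le1$, it suffices to bound $\|w\|_{L^2(Q)}$.

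We may also assume that the hypothesis holds in $L^2_tL^\infty_x$. To see this, decompose $Pw$ by a partition of unity, invert $\theta\partial_t+1-\Delta$ on each piece with zero boundary values, cut off the solutions and subtract their sum. By maximal regularity, the new source lies in $L^2_tH^1\subset L^2_tL^4$. A second such step puts it in $L^2_tW^{1,4}\subset L^2_tL^\infty$.

Now pass to the moving frame $\mathbf z=\xx+\tau\ee$. By \eqref{shape},
\[
P=\partial_t-\Delta-\big(\mathbf a(\mathbf z)+\mathbf a'(t,\mathbf z)\big)\cdot\nabla,\qquad|\mathbf a'|^2\lesssim r^{-2-\e/2}=o(\Lambda).
\]
Here $\mathbf a$ is independent of time: near the origin it is the gradient of the function $\Phi(y,x)$ on $\Omega$, and it is extended smoothly elsewhere. Also $r\sim r_*(\mathbf z)$, where $r_*$ is a similar extension of $r|_{\tau=0}$, and we define $\Lambda$ with $r_*$ in this step. Extend $w$ by zero. For $\tau'>0$ put
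\[
\mathcal N(\mathbf z)=\int_{\tau>\tau'}e^{2\tau/\tau_0}w^2\dd\tau,\qquad\mathcal S(\mathbf z)=\int_{\tau>\tau'}e^{2\tau/\tau_0}|Pw|^2\dd\tau,
\]
where we integrate over the times at which $\xx\in\Omega$. Multiply the equation by $2e^{2\tau/\tau_0}w$, absorb the term in $\mathbf a'$ by $2|\nabla w|^2$, and integrate in time. We obtain, in the sense of distributions,
\[
(-\Delta-\mathbf a\cdot\nabla+2\tau_0^{-1})\mathcal N\le o(\Lambda)\mathcal N+2\sqrt{\mathcal N\mathcal S},\qquad\mathcal S\lessapprox\Lambda^2\varrho_1^{1-2p}.
\]
The function $\mathcal N$ has compact support and vanishes near $0$. On its support, the powers of $r_*$ satisfy \eqref{bar} for the operator on the left. Comparison with a multiple of $(r_*^{1-2p-C\e}+\tau_0^{1-2p-C\e})r_*^{-\e}$ gives $\mathcal N\lessapprox\varrho_1^{1-2p}$, uniformly in $\tau'$. This proves \eqref{L2}.

\textbf{Second Step: Regularity.}
For such $w$ and $0\le\gamma\le\beta$, we claim that
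\begin{equation}\label{reg}
|w|+\varrho_2^2\|Pw\|_Q\lessapprox\varrho_1^\gamma\ \text{ everywhere}\quad\Longrightarrow\quad\|w\|_{Q,2}\lessapprox\varrho_1^\gamma .
\end{equation}
The local energy estimate bounds $w$ in $L^2_tH^2$. The commutator $[P,\partial_t^i]w$ contains only $\nabla\partial_t^{i'}w$ with $i'<i$. So \eqref{L2}, with $p=i-\gamma+C\e$, bounds $\partial_t^iw$ in $L^2_tH^2$ for $i=1,\dots,I$ in turn.

Suppose that $\partial_t^iw$ is bounded in $L^2_t\HH^{n_l+2}_{\sigma_l}$ for all $i\le I-l$. For $i<I-l$, read the equation as an elliptic equation for $\partial_t^iw$. By \eqref{ladder}, two localized applications of Lemma \ref{spaces}(iii), each gaining one derivative, give the same bound with $l+1$ in place of $l$. This proves \eqref{reg}. With $\gamma=0$ and $w=\tau_0^{-\beta}u^0$, it gives $\|u^0\|_{Q,2}\lessapprox\tau_0^\beta$.

\textbf{Third Step: Behaviour at the Singular Point.}
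We work in the chart, on the set $\{r\le\tau_0\}$. Put $Z=u^0/U$ and $\Theta=\ln\bar h+2\ln U$. Then
\begin{equation}\label{Z}
\tilde PZ:=(\jmath D-\Delta-\nabla\Theta\cdot\nabla)Z=\tilde F/U,\qquad\tilde F=\jmath\,(F-Z\,PU).
\end{equation}
Let $\lambda=W_+/(rU)$. Let $V=2W^2e^{-\eta}Y^{-2}$ for $\eta\le3\ell$, and $V=0$ otherwise. Note that $\lambda\lesssim W_+/r+V$. From \eqref{shape},
\begin{gather*}
\partial_2\Theta\sim r\lambda,\qquad\partial_1\Theta=o(W_+),\qquad|\partial_1\nabla\Theta|+r^\e|\partial_t\nabla\Theta|=o(\lambda),\\
\partial_2\Theta=W_++o(W_+)+O(V/W_+),\qquad-\partial_2^2\Theta=V-\partial_yW_++o(V+W_+/r).
\end{gather*}
Take $\mathcal B_0=r^{\beta-1-\e}$, $\mathcal B_1=r^{\beta-1}$ and $\mathcal B_2=r^{\beta-2-\e}/W_+\sim\mathcal B_1$. Since $-\partial_y(W_+\mathcal B_2)\sim W_+\mathcal B_2/r$, we get
\begin{equation}\label{bars}
\tilde P\mathcal B_i\gtrsim\lambda\mathcal B_i\quad(i=0,1),\qquad(\tilde P-\partial_2^2\Theta)\mathcal B_2\gtrsim(\lambda+V)\mathcal B_2 .
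\end{equation}

Write $\partial_0=\partial_t$. Let $\mathsf m$ be the maximum of $|\partial_iZ|/\mathcal B_i$ over $i=0,1,2$ and over $\{r\le\tau_0,\ \tau\ge\tau'\}$. By the second step, these ratios and $\tau_0^{-\beta}|Z|$ are at most $\mathsf m_0=\tau_0^{-C\e}$ on $\{r=\tau_0\}$. Suppose that $\mathsf m>\mathsf m_0$. Integration in $y$ gives $|Z|\lesssim\mathsf m\tau_0^\beta$. As $\mathsf m_0\to\infty$, \eqref{coef} then yields
\[
|\tilde F|+r|\partial_i\tilde F|=o(\mathsf m)\,r^{\beta-2}.
\]
Differentiating \eqref{Z}, we find
\[
|\tilde P\partial_iZ|=o(\mathsf m)\lambda\mathcal B_i\quad(i=0,1),\qquad|(\tilde P-\partial_2^2\Theta)\partial_2Z|=o(\mathsf m)(\lambda+V)\mathcal B_2 .
\]
By \eqref{bars}, the maximum is not attained where $y>0$.

On the wall, \eqref{Z} reduces to $-2\partial_2U\,\partial_2Z=\tilde F$. This gives $|\partial_2Z|=o(\mathsf m)\mathcal B_2$, and $|\partial_2\partial_iZ|=o(\mathsf m)\mathcal B_i/r$ for $i=0,1$. A maximum on the wall with $i\in\{0,1\}$ would require $|\partial_2\partial_iZ|\ge\mathsf m|\partial_2\mathcal B_i|$. So the maximum is not attained on the wall either, and therefore $\mathsf m\le\mathsf m_0$.

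Letting $\tau'\to0$ and integrating, we see that $Z$ has a limit $Z_*$ at the singular point, with $|Z_*|\lesssim\tau_0^{\beta-C\e}$ and $|Z-Z_*|\lessapprox\varrho^\beta$. Put
\[
u_1=u^0-Z_*\,\chi\big(\tau/(2\tau_0)\big)\,\bar U .
\]
Then $|u_1|\lessapprox\varrho_1^\beta$. The two claims follow from \eqref{reg} with $\gamma=\beta$ and from \eqref{res}.
\end{proof}

\begin{proposition}\label{inverse}
For small $\tau_0$ there is a linear map $S:F\mapsto\xi$, with $\xi|_{\partial\Omega}=0$, such that
\[
\varrho_2^{-1}\|\xi\|_{Q,2}+\|D\xi\|_{Q,2}\le\varrho_1^{3\beta/4}\|F\|,\qquad\|\chi_0(PD\xi+B\xi-F)\|\le o(1)\|F\| .
\]
Moreover, $|\nabla^2\xi|\le o(1)\|F\|$ where $\varrho\ge\tau_0^{1/2}$ and $\tau\le2\tau_0$.
\end{proposition}
\begin{proof}
Let $\|F\|=1$.

\textbf{First Step: The Parabolic Part.}
Take $u_1$ from Proposition \ref{para} and put $\xi_1=D^{-1}u_1$. Then
\begin{equation}\label{xi1}
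\|\xi_1\|_{L^\infty_t\HH^{s+2}(Q)}+\|\xi_1\|_{Q,2}\lessapprox\varrho_1^{1+\beta}.
\end{equation}
For $\varrho\le\tau_0^{1-C\e}$, the first bound is Lemma \ref{trans}. For larger $\varrho$, the rescaled flow stays close to the identity during a time $O(\tau_0)$, by \eqref{coef}, and we integrate directly. The time derivatives are bounded by $\partial_t\xi_1=u_1-\bar u\cdot\nabla\xi_1$ and \eqref{ladder}. It remains to cancel $B\xi_1$.

\textbf{Second Step: Smoothing Along the Flow.}
Let $\mathcal X_\sigma$ be the space-time flow of $D$, and let $\omega\in C_c^\infty(0,1)$ have integral $1$. Take a partition of unity $\chi_Q$ subordinate to a cover by cylinders with bounded overlap, and put $\mathsf h_Q=\varrho_1^{1+\sqrt\e}$. Define
\[
\xi^\flat=\sum_{Q:\ \varrho\le\tau_0^{1-\sqrt\e}}\chi_Q\int_0^1\omega(\sigma)\,\xi_1\circ\mathcal X_{-\sigma\mathsf h_Q}\dd\sigma .
\]
Each average differs from $\xi_1$ by $\mathsf h_Q$ times a weighted integral of $u_1\circ\mathcal X_{-\sigma\mathsf h_Q}$. By \eqref{ladder}, these compositions are bounded in $\mathcal F^2$. On the omitted cylinders we use \eqref{xi1} and $\varrho_1/\varrho\lesssim\tau_0^{\sqrt\e}$. In both cases $\|\xi_1-\xi^\flat\|_{Q,2}\lessapprox\varrho\,\varrho_1^{\beta+\sqrt\e}$ for $\tau\le3\tau_0$. Hence
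\begin{equation}\label{e1}
\|\chi_0B(\xi_1-\xi^\flat)\|=o(1).
\end{equation}
On the other hand, each application of $D$ to an average falls on $\omega$ and costs only $\mathsf h_Q^{-1}$. So on rescaled round cylinders,
\begin{equation}\label{flat}
\|\partial_t^i\xi^\flat\|_{L^\infty_t\HH^{s+2-i}}\lesssim\varrho_1^{1+\beta-C\sqrt\e}\qquad(0\le i\le I+1).
\end{equation}

\textbf{Third Step: The Layer Part.}
In the chart, put $\hat B\xi=\mathsf H^{-1}\Div(\mathsf H(\nabla\xi+\nabla\xi^T)\nabla U)$. Its coefficients carry the factor $e^{-\eta}$. Apply Proposition \ref{layer} to $-\chi(\eta/\ell)W^{-2}\hat B\xi^\flat$, and call the solution $(W\zeta,v)$. Comparing the Lagrangian and Eulerian variations of $\R$ gives the identity
\[
-\hat L(U_y\zeta)+\hat B(\ee\zeta)=-\nabla\varphi\cdot\nabla U+\zeta\R_y .
\]
Hence on $\{\chi_*=1\}$ we have $D\zeta=v+U_y\zeta$ and
\begin{equation}\label{cancel}
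-\hat LD\zeta+\hat B(\ee\zeta)=-\hat B\xi^\flat+\zeta\R_y .
\end{equation}
The function $w=\chi(2\eta/\ell)(v+U_y\zeta)$ carries the factor $e^{-\eta/2}$. We continue $\zeta$ out of the layer by setting
\[
\zeta'=\chi(\eta)\zeta+D^{-1}\big\{\chi(2d/d_*)\big(w-D(\chi(\eta)\zeta)\big)\big\}.
\]
The term in braces is supported in $\{\eta\ge1\}$, and by \eqref{D} it contains no derivative of $\zeta$. Following trajectories backwards, we see that for small $\varrho$ we have $D\zeta'=w$, and $\zeta'=\zeta$ on $\{\eta\le\ell/2\}$.

Use Proposition \ref{layer} with $\gamma=\beta-C\sqrt\e$ and with $\gamma=-\beta$, together with \eqref{flat} and Lemma \ref{trans}. By \eqref{ladder} we obtain, for $\varrho\le\tau_0^{1/2}$,
\begin{equation}\label{zeta}
\varrho^{-1}\|\zeta'\|_{Q,2}+\|w\|_{Q,2}+\varrho\|Dw\|_Q\lesssim\varrho_1^{-C\sqrt\e}\min\{\varrho^\beta,\tau_0^{2\beta}\varrho^{-\beta}\}.
\end{equation}
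The bound on $Dw$ uses the time derivative of order $I+1$ in $[\,\cdot\,]$. There is no loss in passing from a round cylinder to the shorter cylinder $Q$. Indeed, the terms without time derivatives are bounded in $L^\infty_t$, and those with $i\ge1$ time derivatives are multiplied by $(\varrho_1/\varrho)^{i-1/2}\le1$.

\textbf{Fourth Step: The Errors.}
Put
\[
SF=\xi_1+\chi(\varrho/\tau_0^{3/4})\,\zeta'\,\ee .
\]
The stated bounds on $SF$ follow from \eqref{xi1} and \eqref{zeta}. In view of Proposition \ref{para}, \eqref{e1} and \eqref{cancel}, the remaining errors are the following.
\begin{itemize}
\item The inertia $Dw$, and the differences between the operators in $\Omega$ and the flat ones. They gain a factor $\varrho$.
\item The term $\zeta\R_y$. It gains $\varrho^{3\beta}$.
\item The terms in $\{\eta\ge\ell/2\}$. They are $O(\varrho^\infty)$.
\item The terms in which a derivative falls on $\chi(\varrho/\tau_0^{3/4})$. By \eqref{zeta}, they gain $\tau_0^{\beta/4}$.
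\end{itemize}
Each gain outweighs the loss $\varrho_1^{-C\sqrt\e}$, so these errors are $o(1)$ in $\|\cdot\|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
Write $\mathcal E(\xi)=\mathcal E(0)+PD\xi+B\xi+\mathcal Q(\xi)$, and let $\xi=SF$ with $\|F\|\le1$. The viscous part of $\mathcal Q$ is at least quadratic. We expand $\mathsf A^{-1}$ in a Neumann series in the algebra $\mathcal F^0$. By \eqref{coef} and Proposition \ref{inverse}, this part is $\lessapprox\varrho_1^{3\beta/2}\varrho_2^{-2}$ in $\|\cdot\|_Q$. The pressure part is $O(\varrho_1^{3\beta/4}\varrho_2^{-1})$. The same bounds hold for the Lipschitz constants with respect to $F$.

Since $\varrho_2\le\varrho_1^{1/2}$, it follows that the map
\[
F\longmapsto\chi_0\big(F-\mathcal E(SF)\big)
\]
has Lipschitz constant $o(1)$ on the unit ball of $\|\cdot\|$. By \eqref{res}, it sends $0$ to an element of norm $o(1)$. For small $\tau_0$ it therefore has a fixed point $F$. With $\xi=SF$ we then have $\mathcal E(\xi)=0$ for $0<\tau\le\tau_0$.

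Since $|\nabla\xi|\lesssim\varrho_1^{3\beta/4}$, the formulas \eqref{push} define a bounded solution $(h,u)$ of \eqref{sw}. It is of class $C^m$, with $h>0$, up to $\tau=0$ except at the singular point. This follows from $\mathcal F^0\subset H^I_{t,\xx}$ and $I\ge m+4$.

At $\xx_*$ we have $X=\xx_*$, $\ln h=\Phi(\tau,0)+O(|\ln\tau|)$, $|\nabla\bar u|\sim W(\tau,0)$ and $|\nabla D\xi|\lesssim\tau^{-1}$. This gives \eqref{rates}.

Finally, consider the time $\tau=\tau_0$ and let $\tau_0\to0$. The functions $\xi$, $\nabla\xi$ and $D\xi$ tend to zero uniformly. So does $\bar h\nabla^2\xi$, by the last claim of Proposition \ref{inverse} and because $\bar h=O(\varrho^\infty)$. Hence \eqref{small} gives $\|h-1\|_{H^1}+\|u\|_{L^2}<\delta$ at this time. We take it as the initial time, so that $T=\tau_0<\delta$. \qed

\section{Appendix}
For $0\le\e<\frac12$ and $\tau\ge0$, put $d=\tau+\tilde d$, where $\tilde d>0$ is defined by $\tau^2\tilde d^{-2}+x^2\tilde d^{-2(1-\e)}=1$. A function $g$ on $\{\tau\ge0\}\setminus\{0\}$ is a \emph{symbol of degree $\gamma$} if $|\partial_\tau^i\partial_x^jg|\lesssim d^{\gamma-i-(1-\e)j}$ for all $i,j$. Here $b=1$.

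\begin{proposition}\label{app}
There is $\beta\in(0,\frac1{16}]$ such that the following holds for all small $\e>0$.

{\rm(i)} There is a symbol $\Phi^0$ of degree $-\e$ such that
\[
\partial_x\Phi^0=\partial_\tau\ln\partial_\tau\Phi^0,\qquad-\Phi^0\sim d^{-\e},\qquad W_0:=\partial_\tau\Phi^0\sim d^{-1-\e}.
\]

{\rm(ii)} The operator $\mathcal P=\partial_x-\partial_\tau W_0^{-1}\partial_\tau$ has a linear right inverse that maps symbols of degree $\gamma-1+\e$ continuously to symbols of degree $\gamma$, for all $|\gamma|\le4\beta$.
\end{proposition}
\begin{proof}
\textbf{First Step: The Case $\e=0$.}
Put
\[
a=\tau-x\quad(x\le0),\qquad a=\tau-x+2xe^{-\tau/x}\quad(x>0).
\]
Away from the origin, $a$ is smooth and positive. It is homogeneous of degree one, and it satisfies $a_x=aa_{\tau\tau}-a_\tau^2$ and $\tau-xa_\tau=a$. By the first identity there is $\Phi_*$ with $\partial_\tau\Phi_*=1/a$ and $\partial_x\Phi_*=-a_\tau/a$, and this function solves the equation in (i). By the second, $\Phi_*-\ln R$ is homogeneous of degree zero, where $R^2=\tau^2+x^2$.

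Next, let $k=R^{-1}e^{\lambda x\tau/R^2}$. The form $(k/a)(\tau\dd x-x\dd\tau)$ is closed. It is the differential of a smooth function $\mathsf G$ that is homogeneous of degree zero, and we may take $\mathsf G\ge1$. We compute
\[
\frac{\mathsf G_x-(a\mathsf G_\tau)_\tau}{k}=\Big(\frac\tau a-\frac{x\tau}{R^2}\Big)+\lambda\,\frac{x^2(x^2-\tau^2)}{R^4}.
\]
The first term on the right is positive for $\tau>0$, because $z-1+2e^{-z}<1+z^2$ for $z>0$. The second is positive at $\tau=0$ if $\lambda>0$. For small $\lambda>0$ we therefore have $\mathsf G_x-(a\mathsf G_\tau)_\tau\gtrsim R^{-1}$.

\textbf{Second Step: The Linear Equation.}
Put
\[
\Phi_\e=-\e^{-1}\exp\big(-\e\Phi_*(\tau,xd^\e)\big),\qquad\mathsf G_\gamma=d^\gamma\,\mathsf G(\tau,xd^\e).
\]
These functions are homogeneous of degrees $-\e$ and $\gamma$ under $(\tau,x)\mapsto(\sigma\tau,\sigma^{1-\e}x)$. On $\{\frac12\le d\le2\}$ we have $\nabla\Phi_\e\to\nabla\Phi_*$ and $\mathsf G_\gamma\to\mathsf G$ smoothly as $\e,\gamma\to0$. Hence there is $\beta\in(0,\frac1{16}]$ such that, uniformly for small $\e$ and $|\gamma|\le4\beta$,
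\[
(\partial_x-\partial_\tau W^{-1}\partial_\tau)\,\mathsf G_\gamma\gtrsim d^{\gamma-1+\e}.
\]
This holds for $W=\partial_\tau\Phi_\e$, and also for every $W$ such that $W/\partial_\tau\Phi_\e-1$ and its derivative $d\,\partial_\tau$ are uniformly small.

Regard $x$ as time. Given a source, solve the parabolic equation on $\{\sigma<\tau<1/\sigma,\ x>-1/\sigma\}$ with zero initial and boundary values. If the source is $O(d^{\gamma-1+\e})$, comparison with $\mathsf G_\gamma$ shows that the solution is $O(d^\gamma)$. For nonnegative sources the solutions increase as $\sigma\to0$. So they converge for all such sources, and the limit is a linear right inverse that does not depend on $\gamma$. After rescaling, the equation is uniformly parabolic on each dyadic annulus. The interior and boundary Schauder estimates therefore give the corresponding weighted bounds for the derivatives.

\textbf{Third Step: The Nonlinear Equation.}
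On each rescaled dyadic annulus, $\Phi_\e$ solves the equation in (i) with an error $O(\e)$. We look for $\Phi^0=\Phi_\e+\Phi'$, with $\Phi'$ in the parabolic H\"older space $C^{2+1/2}$ weighted with degree $-\e$. By the second step, the linearization at $\Phi_\e$ has a right inverse bounded uniformly in $\e$. The remainder is quadratic, so the contraction principle gives a solution $\Phi'$ of norm $O(\e)$. Schauder estimates show that it is a symbol. This proves (i). The second step, with $W=W_0$, then gives (ii).
\end{proof}

\end{document}
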